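# The adaptive measurement complexity of sparse recovery

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to absolute constants, how many adaptive linear measurements are needed for ℓ₂/ℓ₂ recovery of an approximately $k$-sparse vector in $\mathbb R^n$. For a constant approximation factor, the best known bounds were $O(k\log\log(n/k))$ and $\Omega(k+\log\log n)$. Neither is tight. We show that $O(k)$ measurements suffice whenever $k\ge(\log n)^{\gamma}$, for any fixed $\gamma>0$, and that $\Theta(k\log\log n/\log^2(2k))$ are necessary and sufficient when $k\le\log\log n$. We also give matching bounds for all intermediate $k$ and every approximation factor $1+\varepsilon\le 2$.

## 1. Problem and results

Throughout, $\log$ is to base 2 and $\|\cdot\|$ is the Euclidean norm. We write $x_{-k}$ for $x$ with its $k$ largest coordinates in magnitude set to zero.

An adaptive algorithm observes the real numbers $\langle a_1,x\rangle,\dots,\langle a_m,x\rangle$. Each $a_t\in\mathbb R^n$ may depend on the earlier observations and on internal randomness. Let $m^*(n,k,\varepsilon)$ be the least $m$ for which some algorithm, for every $x\in\mathbb R^n$, outputs with probability at least $2/3$ a vector $\hat x$ satisfying
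$$\|x-\hat x\|\le(1+\varepsilon)\|x_{-k}\|.$$

### Previous results

- Indyk, Price and Woodruff [IPW] proved the upper bound $O(\frac k\varepsilon\log\log\frac{\varepsilon n}k)$.
- Nakos, Shi, Woodruff and Zhang [NSWZ] improved it to $O(k\log\log\frac nk+\frac k\varepsilon\log\log\frac1\varepsilon)$.
- The best lower bound, for large $n$, was $\Omega(k/\varepsilon+\log\log n)$. The first term is due to Arias-Castro, Candès and Davenport [ACD], and the second to Price and Woodruff [PW].
- Kamath and Price [KP] proved nearly matching bounds for a constant number $R$ of rounds. Their lower bound is $\Omega(k(\log\frac nk)^{1/R})$ when $\log k<(\log\frac nk)^{1/R}$.

To our knowledge, the gap between $k\log\log n$ and $k+\log\log n$ for unrestricted adaptivity has remained open.

### New results

For real $k\ge1$, put
$$L=\log\log(4n),\qquad \Lambda=\Lambda(n,k)=\frac{L}{\log(2k)},\qquad F(n,k)=k+\frac{k\Lambda}{\log(2+\min\{k,\Lambda\})}.$$

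**Theorem 1.** For all integers $1\le k\le n$ and all $0<\varepsilon\le1$,
$$m^*(n,k,\varepsilon)=\Theta\Big(\min\{k/\varepsilon,\sqrt{kn}\}+F(n,k)\Big).$$

For constant $\varepsilon$ this reads as follows.

| Sparsity | Measurements |
|---|---|
| $k\le\log\log n$ | $\Theta(k\log\log n/\log^2(2k))$ |
| $\log\log n\le k\le\log n$ | $\Theta(k\Lambda/\log(2+\Lambda))$ |
| $k\ge(\log n)^\gamma$, fixed $\gamma>0$ | $\Theta(k)$ |

In the last range the complexity does not depend on the dimension. It is within a constant factor of the cost when the support is known in advance.

Theorem 1 rests on the following two results.

**Theorem 2.** With $O(k/\varepsilon+F(n,k))$ adaptive measurements one can output a $k$-sparse $\hat x$ such that $\|x-\hat x\|^2\le(1+\varepsilon)\|x_{-k}\|^2$ with probability at least $0.95$.

**Theorem 3.** Let $1\le\alpha\le2^{(\log 4n)^{1/3}}$. An adaptive algorithm that achieves $\|x-\hat x\|\le\alpha\|x_{-k}\|$ with probability at least $2/3$ for every $x$ needs $\Omega(F(n,k))$ measurements.

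We do not optimize the constants or the number of rounds.

## 2. Ideas and their sources

Acharya, Canonne, Sun and Tyagi [ACST] study interactivity in structured estimation under communication constraints, local privacy and independent measurement noise. Two features of their work are related to ours.

- Their block-sparse algorithm compresses each block to a randomly signed sum, detects the active block, and spends the remaining budget there.
- Their lower bound breaks a sum of dependent terms into independent pieces, using Baranyai's theorem, so that a change-of-measure bound applies.

Our algorithm resembles the first, and our lower bound takes from the second the general idea of a change of measure. We use none of their theorems as a black box.

**Upper bound.** Iterating "detect, then focus" locates one large coordinate in about $\log\log n$ stages of growing precision, as in [IPW]. Our new observation is that searches at *different* stages can share a measurement, because they can be placed at very different scales. We separate them by successive cancellation, as in superposition coding [C].

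The obstacle is that the value of a coordinate is an unknown real number. It cannot be cancelled until a later stage has measured it more precisely. We therefore store measurements and decode them after a delay. The delay doubles with each stage that shares the measurement, so with $k$ searches about $\log k$ stages can share.

**Lower bound.** A change of measure shows that a location can be learned quickly only when the corresponding value is known precisely. A random bipartition of the blocks decouples them. A rank argument then shows that each measurement substantially improves only $O(\log k)$ values on average.

The reductions in Section 4 follow [GLPS, IPW, NSWZ]. The hard distribution is a $k$-block version of the one in [PW], with Gaussian amplitudes. The averaging over bipartitions is the symmetry behind the sampling lemma of [GW].

## 3. Locating many peaks at once

Call $u\in\mathbb R^n$ *$\delta$-peaked* if $u\ne0$ and $\|u_{-1}\|\le\delta^{500}\|u\|_\infty$. Its *peak* is the index of its largest coordinate.

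**Proposition 4.** Let $0<\delta\le1/2$. Let $u^1,\dots,u^K\in\mathbb R^n$ be unknown, and let one measurement return $\sum_j\langle a^j,u^j\rangle$ for vectors $a^j$ of our choice. There is an adaptive algorithm with $O(F(n,K))$ measurements that outputs $i_1,\dots,i_K$ with the following property. For each $j$ such that $u^j$ is $\delta$-peaked, $i_j$ is its peak with probability at least $1-\delta$. The implied constant does not depend on $\delta$.

Nothing is assumed about the vectors that are not peaked. We call $u^j$ *instance $j$*.

### 3.1 Labels and signed sums

With $\Lambda=\Lambda(n,K)$, set
$$\rho=\max\Big\{16,\big\lfloor\sqrt{\min\{K,\Lambda\}}\big\rfloor\Big\},\qquad h=\big\lceil\tfrac12\log(2K)\big\rceil,\qquad R=\lceil L/\log\rho\rceil.$$
Let $B_1=2^{q_1}$ be the power of two in $[13/\delta,26/\delta)$. Put
$$q_\ell=\rho^{\ell-1}q_1,\qquad B_\ell=2^{q_\ell},\qquad p_\ell=80q_\ell.$$
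Since $B_1\ge16$ and $B_{\ell+1}\ge B_\ell^{16}$, we have
$$\sum_{\ell'<\ell}B_{\ell'}^8\le B_\ell/2,\qquad\sum_{\ell}3/B_\ell\le1,\qquad 2B_{\ell+1}^{-6}\le B_\ell^{-9}.\tag{1}$$

Prepare each instance $u$ independently, as follows.

First measure $\langle g,u\rangle$ for a standard Gaussian vector $g$. If the result is nonzero, divide $u$ by its absolute value, which amounts to rescaling later measurement vectors. A nonzero instance now has $\|u\|=1/|\gamma|$, where $\gamma$ is standard normal.

Next give each index $i$ an independent random sign $s_i$ and an independent uniform *label* of $p_{R+1}$ bits. Cut each label into *digits*: first an initial digit of $p_1$ bits, and then, for each *level* $\ell=1,\dots,R$, a run of $80(\rho-1)$ digits of $q_\ell$ bits. Thus level $\ell$ occupies positions $p_\ell+1,\dots,p_{\ell+1}$. We identify a $q$-bit digit with a multiple of $2^{-q}$ in $[0,1)$.

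Let $\pi$ be a prefix made of whole digits and shorter than a full label. Let $S_\pi$ be the set of indices whose label begins with $\pi$. For $i\in S_\pi$, let $\phi_\pi(i)$ be the next digit of its label. Define
$$V(\pi)=\sum_{i\in S_\pi}s_iu_i,\qquad D(\pi)=\sum_{i\in S_\pi}s_iu_i\phi_\pi(i).$$

The *leader* of $\pi$ is the index $i_\pi\in S_\pi$ with the largest $|u_i|$, with ties broken by index. Put $v(\pi)=s_{i_\pi}u_{i_\pi}$ and $\phi(\pi)=\phi_\pi(i_\pi)$. Both are zero if $S_\pi$ is empty.

The next lemma holds for all prefixes at once. In particular it covers prefixes reached through decoding errors.

**Lemma 5.** For each instance there is a random variable $A$, with $\Pr[A>t]\le3/t$ for all $t>0$, such that every prefix $\pi$ of $p$ bits satisfies
$$|V(\pi)|,\ |D(\pi)|\le A,\qquad |V(\pi)-v(\pi)|,\ |D(\pi)-v(\pi)\phi(\pi)|\le A\,2^{-p/8}.$$

*Proof.* If $u=0$, take $A=0$. Otherwise note that for any set $S$ whose largest coordinate is $i_0$,
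$$\Big(\sum_{i\in S\setminus\{i_0\}}u_i^2\Big)^2\le\sum_{i\ne i'\in S}u_i^2u_{i'}^2,\tag{2}$$
because $u_i^4\le u_i^2u_{i_0}^2$. Random signs satisfy $\mathbb E(\sum s_ic_i)^4\le3(\sum c_i^2)^2$. Two labels share their first $p$ bits with probability $2^{-p}$. Hence
$$Z=\frac1{\|u\|^4}\sum_p2^{p/2}\sum_{|\pi|=p}\Big[(V(\pi)-v(\pi))^4+(D(\pi)-v(\pi)\phi(\pi))^4\Big]$$
has $\mathbb EZ\le6\sum_{p\ge0}2^{-p/2}\le21$. The variable $Z$ is scale invariant, so it is independent of $\gamma$.

Take $A=(1+Z^{1/4})/|\gamma|$. The claimed inequalities follow from the definition of $Z$, and
$$\Pr[A>t]\le\sqrt{2/\pi}\,(1+21^{1/4})/t\le3/t.\qquad\square$$

### 3.2 The algorithm

Each instance maintains a current prefix. To start, measure $V(\emptyset)$ and $D(\emptyset)$ separately for each instance. Take the initial digit nearest to $D(\emptyset)/V(\emptyset)$, or any digit if $V(\emptyset)=0$.

**Schedule.** Split the levels into $E=\lceil R/h\rceil$ *epochs* of at most $h$ consecutive levels. Set $w_\ell=2$ if $\ell$ is the top level of its epoch, and $w_\ell=2w_{\ell+1}$ otherwise.

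A *cell* is a pair $c=(j,\ell)$. Its task is to extend the prefix of instance $j$ from $p_\ell$ to $p_{\ell+1}$ bits. The cell is *posted* at time
$$j+\sum_{\ell'<\ell}(w_{\ell'}+1)$$
and is *read* $w_\ell$ time steps later. So $(j,\ell+1)$ is posted one step after $(j,\ell)$ is read.

An instance may stop. The cell $(j,\ell)$ is *executed* if instance $j$ did not stop at a level below $\ell$. For an executed cell $c=(j,\ell)$, let $\pi_c$ be the prefix of instance $j$ when $c$ is posted. Write $B_c=B_\ell$ and $V_c=V(\pi_c)$.

At each time $t=1,2,\dots$, perform the following three steps.

1. **Post.** For each epoch that has executed cells posted at time $t$, measure and store the *value row* $\sum_cB_c^8V_c$, summed over those cells.

2. **Read.** For each executed cell $c=(j,\ell)$ read at time $t$, let $Y$ be its stored value row. Compute
$$\tilde V_c=B_c^{-8}\Big(Y-\sum_{c'}B_{c'}^8\hat V_{c'}\Big),$$
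where $c'$ ranges over the higher-level cells in that row.
   - If $|\tilde V_c|<1/B_c$, instance $j$ stops.
   - If it stops, or if $\ell$ is the top level of its epoch, measure $V_c$ by itself and set $\hat V_c=V_c$.
   - Otherwise define $\hat V_c=\tilde V_{(j,\ell+1)}$. This number becomes available later.

3. **Extend.** Take all cells, from all epochs, that were just read and did not stop. If there are any, repeat the following $80(\rho-1)$ times. Measure the *digit row* $Y=\sum_cB_c^5D_c$, where $D_c$ is $D$ at the current prefix of the instance of $c$. For each cell, in decreasing order of level, compute
$$\tilde D_c=B_c^{-5}\Big(Y-\sum_{c'}B_{c'}^5\hat D_{c'}\Big),$$
where $c'$ again ranges over the higher-level cells in the row. Let $\hat\phi_c$ be the digit of the cell's level nearest to $\tilde D_c/\tilde V_c$. Append it to the prefix and set $\hat D_c=\tilde V_c\hat\phi_c$.

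Finally, each instance outputs an index whose label equals its completed string. If it stopped, or if no such index exists, it outputs an arbitrary index.

**Step 2 uses only available numbers.** Suppose that $c$ and $c'$, of levels $\ell<\ell'$ in one epoch, are both posted at time $t$.

If $\hat V_{c'}$ is measured directly, it is known at time $t+w_{\ell'}<t+w_\ell$. Otherwise $w_{\ell'}\ge4$, and $\hat V_{c'}$ is known at time
$$t+w_{\ell'}+1+w_{\ell'}/2<t+2w_{\ell'}\le t+w_\ell.$$

**Number of measurements.** An instance spends at most $2^{h+2}$ time steps in an epoch. So the algorithm uses at most:

- $3K$ initial measurements;
- $E(K+2^{h+2})$ value rows;
- $EK$ direct measurements in Step 2;
- $80\rho(K+E2^{h+2})$ digit rows.

Both $\rho$ and $2^h$ are $O(\sqrt K)$, so the total is $O(K(E+\rho))$. Moreover,
$$E\le2+\frac{2\Lambda}{\log\rho},\qquad\log\rho=\Theta\big(\log(2+\min\{K,\Lambda\})\big),\qquad\rho\le16+\sqrt\Lambda=O\Big(1+\frac{\Lambda}{\log(2+\Lambda)}\Big).$$
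The total is therefore $O(F(n,K))$.

### 3.3 Correctness

Two distinct cells are *value mates* if they lie in the same epoch and have the same posting time. They are *digit mates* if they have the same reading time. These relations depend only on the schedule. A cell has at most one mate of each kind at each other level, and none at its own level.

Draw an arrow from each cell to each of its higher-level mates. For each higher-level value mate $(j',\ell')$, also draw an arrow to $(j',\ell'+1)$ if that cell exists. Every arrow increases the level, and a cell has at most three arrows into any one level.

A cell of level $\ell$ is *calm* if $A\le B_\ell$ holds for its own instance and for the instances of all its lower-level mates. A cell is *good* if it and all cells reachable from it are calm.

**Lemma 6.** Let $c$ be a good executed cell. Write $B=B_c$ and $v=v(\pi_c)$.

(a) $|\tilde V_c-v|\le2B^{-6}$.

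(b) If $c$ does not stop, then $\pi_c$ has a leader, and every digit appended by $c$ is the next digit of that leader. In each digit row, $B^5|\hat D_c-D_c|\le3/B$.

*Proof.* We use downward induction on the level $\ell$ of $c$. All cells that $c$ points to are good and have higher level, so the lemma holds for those that are executed.

For a calm cell of level $\ell$, Lemma 5 gives, for every prefix $\pi$ of its instance with at least $p_\ell$ bits,
$$|V(\pi)-v(\pi)|,\ |D(\pi)-v(\pi)\phi(\pi)|\le B_\ell^{-9}.\tag{3}$$
By calmness, Lemma 5 and (1), the lower-level cells contribute at most $B^2/2$ in absolute value to any row containing $c$.

(a) Let $c'=(j',\ell')$ be a higher-level cell in the value row of $c$. We claim that
$$B_{c'}^8|\hat V_{c'}-V_{c'}|\le3/B_{c'}.$$
This is trivial if $V_{c'}$ was measured directly. Otherwise $c'$ did not stop. By (b) for $c'$, the leader of $\pi_{c'}$ is also the leader of $\pi_{(j',\ell'+1)}$. By (a) for $(j',\ell'+1)$ and by (3),
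$$|\hat V_{c'}-V_{c'}|\le2B_{\ell'+1}^{-6}+B_{\ell'}^{-9}.$$
The claim now follows from (1).

By (1), the cancellation errors add up to at most $1$. Hence
$$|\tilde V_c-V_c|\le B^{-8}(B^2/2+1)\le B^{-6}.$$
Together with (3), this proves (a).

(b) Since $|\tilde V_c|\ge1/B$, part (a) gives $v\ne0$, so a leader exists. Suppose that all digits appended so far are the leader's. Then it is still the leader of the current prefix. Let $\phi$ be its next digit.

By (b) for the higher-level digit mates, the cancellation errors add up to at most $1$. Hence $|\tilde D_c-D_c|\le B^{-3}$. By (3) and (a),
$$|\tilde D_c-\tilde V_c\phi|\le B^{-3}+B^{-9}+2B^{-6}\le2B^{-3}.$$
So $|\tilde D_c/\tilde V_c-\phi|\le2B^{-2}<1/(2B)$, and rounding returns $\phi$. Finally,
$$|\hat D_c-D_c|\le2B^{-6}+B^{-9}\le3B^{-6}.\qquad\square$$

*Proof of Proposition 4.* Fix a $\delta$-peaked instance with peak $i^*$, and put $v=s_{i^*}u_{i^*}$. We exclude four events.

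*Some cell of the instance is not good.* Let $n_\ell$ count the level-$\ell$ cells that belong to the instance or are reachable from its cells. Then $n_\ell\le1+3\sum_{\ell'<\ell}n_{\ell'}$, so $n_\ell\le4^{\ell-1}$. By Lemma 5, a level-$\ell$ cell fails to be calm with probability at most $6\ell/B_\ell$. So this event has probability at most
$$\sum_\ell4^{\ell-1}\cdot6\ell/B_\ell\le7/B_1.$$

*The initial digit is wrong.* Since $B_1\le\delta^{-6}$, we have $\|u_{-1}\|\le B_1^{-82}|v|$. By Chebyshev's inequality, except with probability $128B_1^{-4}\le1/B_1$, the other coordinates contribute at most $2^{-p_1}|v|/8$ in absolute value to each of $V(\emptyset)$ and $D(\emptyset)$. In that case the ratio is within $\frac27\,2^{-p_1}$ of the correct digit.

*The peak is small, meaning $|v|<2/B_1$.* We have $|v|\ge\|u\|/2=1/(2|\gamma|)$. So this event has probability at most $4/B_1$.

*Another index has the same label as $i^*$.* Since $\rho^R\ge\log(4n)$, this event has probability at most $n2^{-p_{R+1}}\le1/B_1$.

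Suppose that none of these events occurs. By Lemma 6 and induction on $\ell$, the instance follows the label of $i^*$. It never stops, because
$$|\tilde V_c|\ge2/B_1-2B_c^{-6}\ge1/B_c.$$
So it outputs $i^*$. The failure probability is at most $13/B_1\le\delta$. $\square$

## 4. Proof of Theorem 2

We first record that, whenever $K\ge1$ and $tK\ge1$,
$$F(n,tK)=O\big(\max\{t,\sqrt t\}\big)\,F(n,K).\tag{4}$$
Indeed,
$$\frac{F(n,K)}K=1+\max\Big\{\frac{\Lambda}{\log(2+K)},\ \frac{\Lambda}{\log(2+\Lambda)}\Big\}.$$
This expression is nonincreasing in $K$. Replacing $K$ by $tK$ with $t<1$ multiplies it by at most $(1+\log(1/t))^2$. This proves (4).

**Lemma 7.** With $O(F(n,k/\varepsilon))$ measurements one can find a set $Q$ and the values $x_Q$ with the following property. For any fixed set $H$ with $|H|\le k$, with probability at least $0.99$,
$$\|x_{H\setminus Q}\|^2\le\varepsilon\|x_{H^c}\|^2.$$

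*Proof.* Let $\tau=\|x_{H^c}\|$. For $r\ge1$, put
$$k_r=k2^{1-r},\qquad\varepsilon_r=\frac{\varepsilon}{2r^2},\qquad\delta_r=\frac1{1200r^2},\qquad K_r=\Big\lceil\frac{2k_r}{\varepsilon_r\delta_r^{1001}}\Big\rceil.$$
Start with $Q=\emptyset$. In phase $r=1,\dots,\lfloor\log k\rfloor+1$, hash the indices outside $Q$ independently and uniformly into $K_r$ buckets. Apply Proposition 4, with parameter $\delta_r$, to the restrictions of $x$ to the buckets. Measure the returned coordinates and add them to $Q$.

Since $K_r=O(r^{2004}2^{-r}k/\varepsilon)$, inequality (4) bounds the total cost by $O(F(n,k/\varepsilon))$.

For the analysis we maintain, before phase $r$, a set $U_r\subseteq H\setminus Q$ with
$$|U_r|\le k_r,\qquad\|x_{H\setminus(Q\cup U_r)}\|^2\le\sum_{r'<r}\varepsilon_{r'}\tau^2.$$
Initially $U_1=H$. The invariant implies that the squared mass outside $Q\cup U_r$ is at most $2\tau^2$.

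Call $i\in U_r$ *heavy* if $x_i^2>\varepsilon_r\tau^2/k_r$. A heavy index $i$ shares a bucket with another element of $U_r$ with probability at most $\delta_r$. The squared mass in its bucket from outside $U_r$ has mean at most $2\tau^2/K_r\le\delta_r^{1001}x_i^2$. So with probability at least $1-2\delta_r$, its bucket is $\delta_r$-peaked with peak $i$. Hence $i$ is missed with probability at most $3\delta_r$.

Let $U_{r+1}$ be the set of missed heavy indices. By Markov's inequality, $|U_{r+1}|\le k_r/2$ except with probability $6\delta_r$. The indices of $U_r$ that are not heavy have squared mass at most $\varepsilon_r\tau^2$. So the invariant is preserved.

After the last phase, $k_{r+1}<1$ and $U_{r+1}$ is empty. The lemma follows because $\sum_r6\delta_r<0.01$ and $\sum_r\varepsilon_r\le\varepsilon$. $\square$

To separate $\varepsilon$ from $n$, we apply Lemma 7 in a smaller dimension. Put
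$$\delta=\frac1{100k},\qquad\theta=\delta^{500}\frac\varepsilon k,\qquad M=\lceil800k^2/\theta^4\rceil.$$

**Algorithm.**

1. Choose a uniformly random map $\kappa:[n]\to[M]$ and random signs $s_i$. Define $y\in\mathbb R^M$ by $y_b=\sum_{\kappa(i)=b}s_ix_i$.
2. Apply Lemma 7 to $y$, obtaining $Q$. Let $Q'$ consist of the $k$ elements of $Q$ with the largest $|y_b|$, or all of $Q$ if $|Q|<k$.
3. Apply Proposition 4, with parameter $\delta$, to the restrictions of $x$ to the buckets in $Q'$. Pad with zero instances so that $K=k$.
4. Measure the returned coordinates, and let $\hat x$ be the restriction of $x$ to them.

We have $\Lambda(M,k/\varepsilon)=O(1)$, so Step 2 costs $O(k/\varepsilon)$. Steps 3 and 4 cost $O(F(n,k))$.

**Analysis.** Let $H$ index the $k$ largest coordinates of $x$, and let $\tau=\|x_{-k}\|$. For a bucket $b$, let $\xi_b$ be the magnitude of its largest coordinate. Let $\mu_b$ be the squared mass of its other coordinates, and $r_b$ their signed sum. All three are zero for an empty bucket.

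The map $\kappa$ is injective on $H$ except with probability $k^2/M\le0.01$. On that event, bound $\mu_b^2$ by (2) for buckets that miss $H$, and by $\tau^2\mu_b$ for buckets that meet $H$. Since $\mathbb E[r_b^4\mid\kappa]\le3\mu_b^2$, we obtain
$$\mathbb E\Big[\mathbf 1_{\text{injective}}\sum_b(\mu_b^2+r_b^4)\Big]\le\frac{4(k+1)\tau^4}M\le0.01\,\theta^4\tau^4.$$
Also $\mathbb E\|y_{\kappa(H)^c}\|^2\le\tau^2$.

By Markov's inequality, Lemma 7 and Proposition 4, all of the following hold with probability at least $0.95$:

- $\kappa$ is injective on $H$;
- $\mu_b\le\theta^2\tau^2$ and $\big||y_b|-\xi_b\big|\le\theta\tau$ for every $b$;
- $\|y_{\kappa(H)\setminus Q}\|^2\le100\varepsilon\tau^2$;
- the peak of every $\delta$-peaked bucket in $Q'$ is found.

Assume that they hold. Every bucket with $\xi_b^2>\varepsilon\tau^2/k$ is $\delta$-peaked, so
$$\|\hat x\|^2\ge\sum_{b\in Q'}\xi_b^2-\varepsilon\tau^2.$$
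The buckets in $\kappa(H)\setminus Q$ satisfy $\sum_b\xi_b^2\le(200\varepsilon+2k\theta^2)\tau^2$.

If $(\kappa(H)\cap Q)\setminus Q'$ is nonempty, then $|Q'|=k$. So each of its buckets $b$ can be paired with a distinct $b'\in Q'\setminus\kappa(H)$. We have $\xi_b\le\xi_{b'}+2\theta\tau$ and $\xi_{b'}\le\tau$. Hence $\xi_b^2\le\xi_{b'}^2+8\theta\tau^2$.

Since $k\theta\le\varepsilon$, these bounds give $\|\hat x\|^2\ge\|x_H\|^2-211\varepsilon\tau^2$. Therefore
$$\|x-\hat x\|^2=\|x\|^2-\|\hat x\|^2\le(1+211\varepsilon)\tau^2.$$
Replacing $\varepsilon$ by $\varepsilon/211$ proves Theorem 2. $\square$

## 5. Proof of Theorem 3

At least $k$ measurements are always necessary. A standard Gaussian vector on the first $k$ coordinates must be recovered exactly, and after fewer than $k$ measurements its conditional law has no atoms.

Since $F(n,k)\le k(1+\Lambda)\le2kL$, we may assume that $\Lambda$ exceeds a large absolute constant and that the algorithm uses at most $kL$ measurements. In particular, $L$ is large and $2k\le2^{L/100}$.

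### 5.1 The hard distribution

Let $N=\lfloor n/k\rfloor$. Use $kN$ coordinates, indexed by $(j,i)\in[k]\times[N]$, and set the remaining coordinates to zero. Let $\beta=5000\alpha k^2$ and
$$x=g+\beta\sqrt N\sum_{j=1}^kv_j\,e_{(j,z_j)}.$$
Here $g\sim\mathcal N(0,I_{kN})$, $v\sim\mathcal N(0,I_k)$, and $z$ is uniform on $[N]^k$, all independently. Fix the algorithm's randomness so that it succeeds with probability at least $2/3$ on this distribution.

With probability at least $0.98$, we have both $\|g\|\le10\sqrt{kN}$ and $\min_j|v_j|\ge1/(100k)$. If the algorithm also succeeds, then $\hat x$ is within $20\alpha\sqrt{kN}$ of $x-g$. Each nonzero entry of $x-g$ has magnitude at least $50\alpha k\sqrt N$. So the position $\hat z_j$ of the largest entry of $\hat x$ in block $j$ equals $z_j$. Thus $\Pr[\hat z=z]>1/2$.

Append the $k$ measurements $e_{(j,\hat z_j)}$. This at most doubles the number of measurements. Call the new number $m$, so that $k\le m\le2kL$.

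By Gram–Schmidt, we may take $a_1,\dots,a_m$ orthonormal, replacing any redundant measurement by a new orthogonal one. The observations are
$$y_t=\langle w_t,v\rangle+\langle a_t,g\rangle,\qquad w_t(j)=\beta\sqrt N\,a_t(j,z_j).$$
By rotation invariance, $\langle a_t,g\rangle$ is standard normal conditionally on $(z,v,y_{<t})$.

For $S\subseteq[k]$ and $j\in[k]$, define
$$M_t=I_k+\sum_{s\le t}w_sw_s^{\mathsf T},\qquad P_j^S(t)=\min\big\{u^{\mathsf T}M_tu:\ u_j=1,\ \operatorname{supp}u\subseteq S\cup\{j\}\big\}.$$
One can think of $P_j^S(t)$ as the posterior precision of $v_j$ when $z$ and the values outside $S\cup\{j\}$ are known. It is nondecreasing in $t$. It depends on $S$ only through $S\cup\{j\}$. It satisfies $1\le P_j^S(t)\le(M_t)_{jj}$.

If $\hat z=z$, then every $e_{(j,z_j)}$ lies in the span of the measurements. In that case $M_m=(1+\beta^2N)I_k$, so
$$P_j^S(m)>N\qquad\text{for all }S\text{ and }j.\tag{5}$$

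Put $b=\ln\big(400(m+1)(1+\beta^2m)(1+10^4k^2)\big)$. Then $2\ln k\le b=O(2^{L/3})$. We also have $m\le L2^{L/100}$ and $\ln N\ge2^{L-2}$. Since $L$ is large,
$$\ln N\ge2^{L/2}\,mb.\tag{6}$$

### 5.2 The change of measure

The entry $(M_t)_{jj}$ measures how strongly the algorithm has focused on the true location $z_j$. The next lemma bounds it in terms of earlier precisions.

**Lemma 8.** With probability at least $0.98$, the following holds simultaneously for all $S\subseteq[k]$ and all choices of times $\tau_j\in[m]$ for $j\notin S$:
$$\sum_{j\notin S}\ln(M_{\tau_j})_{jj}\le mb+\sum_{t=1}^m\ \max_{j\notin S,\ \tau_j>t}\ln P_j^S(t).\tag{7}$$
An empty maximum is zero.

*Proof.* Fix $S$ and deterministic times $\tau_j$. Let $J=[k]\setminus S$.

*The true law.* Let $W$ be the $m\times k$ matrix with rows $w_t^{\mathsf T}$. Write $W_j$ for its $j$th column and $W_S$ for the columns in $S$. Take the Cholesky factorization
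$$I_m+W_SW_S^{\mathsf T}=CC^{\mathsf T},$$
where $C$ is lower triangular with positive diagonal. The leading $t\times t$ blocks of $C$ and $C^{-1}$ depend only on $(y_{<t},z_S)$.

For $j\in J$, put $\omega^j=C^{-1}W_j$. Then $\omega^j_t$ depends only on $(y_{<t},z_S,z_j)$. We use the identity
$$\min_u\big(\|u\|^2+\|w+Uu\|^2\big)=w^{\mathsf T}(I+UU^{\mathsf T})^{-1}w.$$
Applied to the first $t$ rows of $W_j$ and $W_S$, it gives
$$P_j^S(t)=1+\sum_{s\le t}(\omega_s^j)^2.\tag{8}$$

Let $\varphi$ be the standard normal density. The density of $y$ given $(z,v)$ is $\prod_t\varphi(y_t-\langle w_t,v\rangle)$. For fixed $y$ and $z$ the matrix $W$ is fixed, so we can integrate out the Gaussian vector $v_S$. The density of $y$ given $(z,v_J)$ is therefore
$$p=\prod_t\frac{\varphi(\xi_t)}{C_{tt}},\qquad\xi_t=(C^{-1}y)_t-\sum_{j\in J}v_j\omega_t^j.$$

*A reference law.* Let $\psi(s)=1/(\pi(1+s^2))$ be the Cauchy density. Define
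$$q=\prod_t\frac{\psi(\zeta_t)}{C_{tt}},\qquad\zeta_t=(C^{-1}y)_t-\sum_{j\in J:\ \tau_j\le t}v_j\omega_t^j.$$
The quantity $\zeta_t$ equals $y_t/C_{tt}$ plus a function of $y_{<t}$, $z_S$, and the pairs $(z_j,v_j)$ with $\tau_j\le t$. So the $t$th factor of $q$ is a probability density in $y_t$.

Together with the prior on $(z,v_J)$, the density $q$ defines a law $\mathbb Q$. It can be sampled as follows. First draw $z_S$. Then, for $t=1,\dots,m$, draw the pairs $(z_j,v_j)$ with $\tau_j=t$ one at a time, and then draw $y_t$.

In this order, $z_j$ is drawn uniformly after $a_1,\dots,a_{\tau_j}$ have been determined. The entry
$$(M_{\tau_j})_{jj}=1+\beta^2N\sum_{s\le\tau_j}a_s(j,z_j)^2$$
is determined at that moment. Its conditional mean, given all earlier draws, is at most $1+\beta^2m$. Consequently
$$\mathbb E\Big[\frac qp\prod_{j\in J}(M_{\tau_j})_{jj}\Big]=\mathbb E_{\mathbb Q}\prod_{j\in J}(M_{\tau_j})_{jj}\le(1+\beta^2m)^k.$$

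There are $(m+1)^k$ choices of $(S,\tau)$. By Markov's inequality, with probability at least $0.99$ all of them satisfy
$$\prod_{j\in J}(M_{\tau_j})_{jj}\le100(m+1)^k(1+\beta^2m)^k\cdot\frac pq.\tag{9}$$

*The likelihood ratio.* Let $\Delta_t=\zeta_t-\xi_t=\sum_{j\in J:\,\tau_j>t}v_j\omega_t^j$. Since $(1+s^2)\varphi(s)\le1/2$ for all $s$,
$$\frac{\varphi(\xi_t)}{\psi(\zeta_t)}\le2\pi\varphi(\xi_t)(1+\xi_t^2)(1+\Delta_t^2)\le4(1+\Delta_t^2).$$
With probability at least $0.99$ we have $\|v\|_1\le100k$. Then (8) gives, for all $(S,\tau)$ and all $t$,
$$\ln(1+\Delta_t^2)\le\ln(1+10^4k^2)+\max_{j\in J,\ \tau_j>t}\ln P_j^S(t).$$
Substitute these bounds into (9), take logarithms, and use $k\le m$. This proves (7). $\square$

The events (5) and (7) hold together with positive probability. Fix an outcome on which both hold. The rest of the proof is deterministic.

### 5.3 Precision can be renewed only rarely

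For integers $0\le a<a'\le m$, call the interval $(a,a']$ an *$S$-refresh of $j$* if
$$P_j^S(a')>k^2(M_a)_{jj}.$$

**Lemma 9.** Fix $S$. For each $j\in S$, choose any family of pairwise disjoint $S$-refreshes of $j$. The total number of chosen intervals is at most $7m\log(2k)$.

*Proof.* We first show that a window $(s,s+d]\subseteq(0,m]$ contains $S$-refreshes of at most $d$ different indices in $S$.

Let $G$ be the set of such indices. By monotonicity, $P_j^S(s+d)>k^2(M_s)_{jj}$ for each $j\in G$. Suppose that $|G|>d$. Then some nonzero vector $u$ supported on $G$ is orthogonal to $w_{s+1},\dots,w_{s+d}$. Choose $j\in G$ to maximize $u_j^2(M_s)_{jj}$. Then $u_j\ne0$, and
$$u_j^2P_j^S(s+d)\le u^{\mathsf T}M_{s+d}u=u^{\mathsf T}M_su\le\Big(\sum_i|u_i|\sqrt{(M_s)_{ii}}\Big)^2\le k^2u_j^2(M_s)_{jj}.$$
This is a contradiction.

Now fix a power of two $d<k$. Consider the chosen intervals whose length is in $[d,2d)$ and whose left endpoint is in $[id,(i+1)d)$. By disjointness, each index has at most one such interval. All of them lie in one window of length at most $3d$, so there are at most $3d$ of them.

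Summing over $i$, at most $3d\lceil m/d\rceil\le6m$ chosen intervals have length in $[d,2d)$. There are $\lceil\log k\rceil$ values of $d$. Finally, each index has at most $m/k$ chosen intervals of length at least $k$. The total is at most $6m\lceil\log k\rceil+m\le7m\log(2k)$. $\square$

### 5.4 Many refreshes are needed

Let $T=m/k\ge1$. We prove two lower bounds on $T$.

**First bound: $T=\Omega(\Lambda/\log(2+\Lambda))$.**

Let $b_\ell=(9T)^\ell b$, and let $R\ge0$ be the largest integer with $b_R<\ln N$. By (6),
$$(R+1)\log(9T)\ge L/2.\tag{10}$$
For $0\le\ell\le R$, let $\tau_j^S(\ell)$ be the first time $t$ at which $\ln P_j^S(t)>b_\ell$. By (5), this time lies in $[m]$.

Let $r(j,S)$ be the number of $\ell\in\{0,\dots,R-1\}$ for which $(\tau_j^S(\ell),\tau_j^S(\ell+1)]$ is an $S$-refresh of $j$. Note that $r(j,S)=r(j,S\cup\{j\})$.

Fix $S$ and $\ell<R$, and apply (7) with $\tau_j=\tau_j^S(\ell)$. Every maximum on the right is at most $b_\ell$, so
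$$\sum_{j\notin S}\ln(M_{\tau_j})_{jj}\le2mb_\ell.$$
Thus all but at most $k/4$ of the indices $j\notin S$ satisfy $\ln(M_{\tau_j})_{jj}\le8Tb_\ell$. For each of these,
$$\ln\big(k^2(M_{\tau_j})_{jj}\big)\le9Tb_\ell=b_{\ell+1}.$$
It follows that $\tau_j^S(\ell+1)>\tau_j^S(\ell)$, and that the interval between these two times is an $S$-refresh of $j$. Hence
$$\sum_{j\notin S}r(j,S)\ge R\,(k-|S|-k/4).$$

Now average over a uniformly random $S\subseteq[k]$. The bijection $(j,S)\mapsto(j,S\cup\{j\})$ and Lemma 9 give
$$\frac{Rk}4\le\mathbb E_S\sum_{j\notin S}r(j,S)=\mathbb E_S\sum_{j\in S}r(j,S)\le7m\log(2k).$$
So $R+1\le29T\log(2k)$. By (10), $\Lambda\le58T\log(9T)$, which proves the first bound.

**Second bound: $T=\Omega(\Lambda/\log(2+k))$.**

Write $P_j=P_j^{[k]}$, and put
$$f_j(t)=mb+\sum_{1\le s<t}\ln P_j(s).$$
Inequality (7) with $S=[k]\setminus\{j\}$ says that $\ln(M_t)_{jj}\le f_j(t)$ for all $t\in[m]$. By (5) and (6), $f_j(m)/f_j(1)\ge2^{L/2}$.

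For each $j$, partition $(1,m]$ greedily. Starting from $a$, end the current interval at the first $a'>a$ with $P_j(a')>k^2(M_a)_{jj}$, or at $m$ if there is no such time. For $a\le s<a'$, we have
$$\ln P_j(s)\le2\ln k+f_j(a)\le2f_j(a).$$
So across an interval of length $d$, the function $f_j$ grows by a factor of at most $1+2d\le3d$.

For each $j$, all intervals except possibly the last are $[k]$-refreshes. By Lemma 9, there are at most $8m\log(2k)$ intervals over all $j$. Their lengths add up to at most $km$. Using $\log(3d)\le\log(3k)+d/k$, we get
$$\frac{kL}2\le\sum_{\text{intervals}}\log(3d)\le8m\log(2k)\log(3k)+m.$$
This proves the second bound.

The two bounds, together with $T\ge1$, give $m=\Omega(F(n,k))$. This proves Theorem 3. $\square$

## 6. Dependence on ε and proof of Theorem 1

Put $\varepsilon_0=\sqrt{k/n}$, so that $k/\varepsilon_0=\sqrt{kn}$.

### Upper bound

For $\varepsilon\ge\varepsilon_0$, apply Theorem 2.

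For $\varepsilon<\varepsilon_0$, let $d=\lceil800\sqrt{kn}\rceil$. If $d\ge n$, measure all of $x$. Otherwise run Theorem 2 with $\varepsilon_0$. Then measure the projection of $x-\hat x$ onto a uniformly random $d$-dimensional subspace, and add it to $\hat x$.

The fraction of the squared error that this removes has law $\mathrm{Beta}(d/2,(n-d)/2)$. Its mean is $d/n$ and its variance is at most $2d/n^2$. By Chebyshev's inequality, it is at least $d/(2n)\ge\varepsilon_0$ with probability at least $0.99$. So with probability at least $0.94$, the final squared error is at most
$$(1-\varepsilon_0)(1+\varepsilon_0)\|x_{-k}\|^2\le\|x_{-k}\|^2.$$

### Lower bound

Theorem 3 gives $m^*=\Omega(F(n,k))$. We also know that $m^*\ge k$ and that $m^*$ is nonincreasing in $\varepsilon$. It therefore remains to prove $m^*=\Omega(k/\varepsilon)$ for $\varepsilon_0\le\varepsilon\le1/15$. This bound is essentially that of [ACD]. We include a proof in order to cover the whole range.

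Use $k$ blocks of size $N=\lfloor n/k\rfloor$. Then $N\ge1/(2\varepsilon^2)\ge100$. We may assume that $m\le k/\varepsilon\le2\varepsilon kN$. Let
$$x=g+\sigma,\qquad\sigma=\mu\sum_jv_je_{(j,z_j)},\qquad\mu^2=16000\,\varepsilon N.$$
Here $g$ and $z$ are as in Section 5.1, and the $v_j$ are independent fair bits in $\{0,1\}$. As before, take the algorithm to be deterministic with orthonormal measurements.

*A successful algorithm finds many locations.* Let $\Pi$ project onto the orthogonal complement of the measurements. The vector $\hat\sigma=\Pi\hat x+(I-\Pi)x$ can be computed from the observations $y$. Put
$$r=\Pi(\sigma-\hat x),\qquad\chi=\|(I-\Pi)g\|^2.$$
Then $\mathbb E\chi=m$. Given $(\sigma,y)$, the vector $\Pi g$ is standard Gaussian in the range of $\Pi$. So $\langle g,r\rangle=\gamma\|r\|$ for a random variable $\gamma$ with $\mathbb E\gamma^2\le1$.

If the algorithm succeeds, then $\|\Pi g+r\|^2\le(1+3\varepsilon)\|g\|^2$. Expanding, and using $2|\gamma|\|r\|\le2\gamma^2+\|r\|^2/2$, we obtain
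$$\|\hat\sigma-\sigma\|^2=\|r\|^2+\chi\le4\gamma^2+6\varepsilon\|g\|^2+3\chi.$$
The right side has mean at most $20\varepsilon kN$. So it is at most $2000\varepsilon kN$ with probability at least $0.99$.

Let $\hat z_j$ maximize $\hat\sigma$ in block $j$. A block with $v_j=1$ and $\hat z_j\ne z_j$ contributes at least $\mu^2/2$ to $\|\hat\sigma-\sigma\|^2$. On the events above, there are therefore at most $k/4$ such blocks.

Let $X=\#\{j:v_j=1,\ \hat z_j=z_j\}$. Since $\Pr[\sum_jv_j\ge k/2]\ge1/2$, we have $X\ge k/4$ with probability at least $2/3-0.01-1/2>0.15$. Hence $\mathbb EX\ge0.0375k$.

*Few measurements find few locations.* Let $\mathbb P_j$ be the law of $y$ given $v_j=0$. Let $\mathbb P_{j,i}$ be its law given $v_j=1$ and $z_j=i$. Conditioning on the signals in the other blocks and using the chain rule,
$$\mathrm{KL}(\mathbb P_j\,\|\,\mathbb P_{j,i})\le\frac{\mu^2}2\,\mathbb E\Big[\sum_ta_t(j,i)^2\ \Big|\ v_j=0\Big]\le\mu^2\,\mathbb E\sum_ta_t(j,i)^2.$$
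The average of these divergences over $(j,i)$ is at most $\mu^2m/(kN)=16000\,\varepsilon m/k$. By Pinsker's and Jensen's inequalities,
$$\mathbb EX\le\frac k2\Big(\frac1N+\sqrt{8000\,\varepsilon m/k}\Big).$$
Since $N\ge100$, comparing the two bounds on $\mathbb EX$ gives $m=\Omega(k/\varepsilon)$. This completes the proof of Theorem 1. $\square$
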